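\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Mean}{\mathbf{M}}
\newcommand{\LL}{\mathbf{L}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\vre}{\varepsilon}
\newcommand{\bs}{{\boldsymbol\sigma}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\ASL}{ASL}
\DeclareMathOperator{\Poly}{Poly}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
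\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\title[A problem of Erd\H{o}s and Graham and dynamics]{On a problem of
Erd\H{o}s and Graham and dynamics on the space of colorings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that in every finite coloring of the plane, measurable or not,
some color class contains the vertices of a parallelogram of every
prescribed area. This answers a question of Erd\H{o}s and Graham. More
generally, for $d\ge2$, one color class in $\R^d$ contains affine images,
of every nonzero determinant, of every finite set with algebraic
coordinates. Algebraicity cannot be dropped: for a field $K\subseteq\R$,
the constant colorings are the only minimal subsystems for the action of
$\SL_d(K)\ltimes K^d$ on finite colorings of $K^d$ precisely when $K$ is
algebraic over $\Q$. We also obtain a multidimensional Szemer\'edi theorem
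in which the determinant of the copy is fixed in advance.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A \emph{coloring} of a set is an arbitrary map from it to a finite set.
Graham \cite{Gr} proved that for every coloring of $\R^2$, some color class
contains the vertices of a triangle of every prescribed area. In 1979
Erd\H{o}s and Graham \cite{EG} asked whether the same holds for rectangles,
or at least for parallelograms.

Kova\v{c} \cite{Ko} settled the case of rectangles by coloring the plane
with $25$ colors so that no rectangle of area one has monochromatic
vertices. For parallelograms he found a partial obstruction. Given finitely
many directions and $\vre>0$, there is a coloring in which every
monochromatic parallelogram of area one has an angle at most $\vre$, and
has no side in any of the given directions. He left the question for
parallelograms open, and to our knowledge it has remained so. We show that
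the answer is positive.

\begin{thm}\label{thm:parallelogram}
For every coloring of $\R^2$ there is a color class which contains, for
every $t>0$, the four vertices of a parallelogram of area $t$.
\end{thm}

The proof gives much more. Call $E\subseteq\R^d$ \emph{large} if it has
positive measure for some translation invariant, finitely additive
probability measure defined on all subsets of $\R^d$. Such measures exist,
so every coloring has a large color class.

\begin{thm}\label{thm:large}
Let $d\ge2$ and let $E\subseteq\R^d$ be large. For every finite set
$F\subset\R^d$ whose points have algebraic coordinates, and every real
$t\ne0$, there are $v\in\R^d$ and a real $d\times d$ matrix $L$ such that
$\det L=t$ and $v+LF\subseteq E$.
\end{thm}

Theorem \ref{thm:parallelogram} is the case $F=\{0,1\}^2$. Parallelepipeds
in $\R^d$ and affinely regular polygons are covered as well. Gallai's
theorem also produces monochromatic affine copies of $F$, but it gives no
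control over their volume.

Our approach is dynamical, and its main step is a recurrence theorem.

\begin{thm}\label{thm:recurrence}
Let $K$ be a number field, $d\ge2$, $F\subset K^d$ finite and $\delta>0$.
There is $c>0$ with the following property. Let $(T_v)_{v\in K^d}$ be an
action of $K^d$ by homeomorphisms of a compact metric space, preserving a
probability measure $\mu$, and let $A$ be a Borel set with
$\mu(A)\ge\delta$. Then for some $L\in\SL_d(K)$,
\[
\mu\Big(\bigcap_{p\in F}T_{Lp}^{-1}A\Big)\ge c .
\]
\end{thm}

For a field $K$ put $\ASL_d(K)=\SL_d(K)\ltimes K^d$. This group acts on the
compact space $\{1,\dots,r\}^{K^d}$ of $r$-colorings of $K^d$, and the fixed
points are the constant colorings. Combining Theorem \ref{thm:recurrence}
with a construction in \S\ref{sec:finitary}, we find exactly when there are
other minimal subsystems.

\begin{cor}\label{cor:minimal}
Let $d\ge2$ and let $K$ be a subfield of $\R$. The following are equivalent.
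\begin{itemize}
\item[(i)] For every $r$, every minimal subsystem of
$(\{1,\dots,r\}^{K^d},\ASL_d(K))$ is a fixed point.
\item[(ii)] $K$ is algebraic over $\Q$.
\end{itemize}
\end{cor}

In particular, Theorem \ref{thm:large} is false for some finite sets with
transcendental coordinates. In the plane six points suffice.

The model for Corollary \ref{cor:minimal} is a theorem of Solan, Solomon and
Weiss \cite{SSW}. They answered a question of Gowers on Danzer sets by
proving that the action of $\ASL_d(\R)$ on closed subsets of $\R^d$ has only
trivial minimal subsystems. In the corollary we follow them and
read a problem about figures of fixed volume as a problem about orbit
closures. Their proof and ours both move the points by shears, which slide them along
parallel lines at different speeds and cost nothing in volume. In
\cite{SSW} shears in one direction are enough. Here they are not (see
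\S\ref{sec:subgroups}), and we must average over the direction too.

There is a related problem of classifying invariant measures, which
Fr\k{a}czyk and Machado \cite{FM} solved for the action of $\ASL_d(\Z)$ on
$\{0,1\}^{\Z^d}$, $d\ge3$. Since $\SL_d$ is not amenable, a coloring need
not give rise to such a measure, and we use only invariance under
translations.

Theorem \ref{thm:recurrence} also has a finitary consequence. Write
$[N]=\{1,\dots,N\}$.

\begin{thm}\label{thm:finitary}
For every $d\ge2$, finite $F\subset\Z^d$ and $\delta>0$ there are positive
integers $q,N_0$ such that the following holds for $N\ge N_0$. Every
$S\subseteq[N]^d$ with $\#S\ge\delta N^d$ contains a set $v+LF$, where
$v\in\Z^d$ and $L$ is an integer matrix with $\det L=q^d$.
\end{thm}

The earlier results of this kind that we know concern simplices. For
triangles the statement goes back to a remark in \cite{Gr}, which is worked
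out in \cite{BK}. Bj\"orklund and Fish \cite{BF} showed that the volumes of
simplices in a subset of $\Z^d$ of positive upper density contain an
infinite arithmetic progression.

Several of our tools have close precedents. Reducing a recurrence problem to
equidistribution on nilmanifolds is the scheme of \cite{BLL}. Averages over
products of unipotent subgroups appear in \cite{BuF}, and averages invariant
under the affine group of a field in \cite{BM}. The choice of an extension
of nearly maximal energy is a form of the sated extensions of \cite{Au}. The
main new ingredient is Proposition \ref{prop:nil}, which says that the values
of a nilsequence on $LF$ carry no information about $\det L$. We use three
deep theorems without proof, and state them in \S\ref{sec:prelim}.

\section{Preliminaries}\label{sec:prelim}

Throughout, $U$ is a finite dimensional vector space over $\Q$, regarded as a
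discrete group. A \emph{lattice} in $U$ is a finitely generated subgroup
which spans $U$. We write $\E_{t\in\Phi}$ for the average over a finite set
$\Phi$, $\TT=\R/\Z$, and $\Delta_hP(v)=P(v+h)-P(v)$. A \emph{$U$-system} is
a compact metric space $X$ with an action $(T_v)_{v\in U}$ by homeomorphisms
and an invariant Borel probability measure $\mu$. Functions on $X$ are real
valued, and $T_vf=f\circ T_v$.

A \emph{mean} on a set is a positive linear functional on its bounded
functions which assigns $1$ to the constant $1$. A bounded function on $U$
\emph{has average $c$} if its averages along every F{\o}lner sequence tend to
$c$. Equivalently, for every $\vre>0$ there is a finite $\Phi\subset U$ such
that its average on each translate of $\Phi$ is within $\vre$ of $c$. In that
case every translation invariant mean assigns it the value $c$.

We will use the following standard consequence of $s$ applications of the
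Cauchy--Schwarz inequality. If $a,b_1,\dots,b_s$ are real functions on
$\Phi^s$, $|b_i|\le1$, and $b_i$ does not depend on the $i$th variable, then
\begin{equation}\label{eq:box}
\Big|\E_{t\in\Phi^s}\,a(t)\prod_{i=1}^sb_i(t)\Big|^{2^s}\le
\E_{t^0,t^1\in\Phi^s}\prod_{\omega\in\{0,1\}^s}
a(t_1^{\omega_1},\dots,t_s^{\omega_s}).
\end{equation}
When $\Phi$ lies in an abelian group we abbreviate
$t^\omega=t_1^{\omega_1}+\dots+t_s^{\omega_s}$. If $\Phi$ is a finite abelian
group and $a(t)=f(t_1+\dots+t_s)$, the right side of \eqref{eq:box} is the
$2^s$th power of the Gowers norm $\|f\|_{U^s}$.

The first result we quote is the multidimensional Szemer\'edi theorem,
applied in a lattice containing $F$.

\begin{thm}[Furstenberg--Katznelson \cite{FK}]\label{thm:FK}
For finite $F\subset U$ and $\delta>0$ there are a nonempty finite
$S\subset U$ and $R\ge1$ such that every subset of $S$ with at least
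$\delta\,\#S$ elements contains $v+\ell F$ for some $v\in U$ and $\ell\in[R]$.
\end{thm}

A \emph{nilmanifold} is a quotient $Y=G/\Gamma$, where $G$ is a connected,
simply connected nilpotent Lie group and $\Gamma$ is discrete and cocompact.
It carries its Haar probability measure. A \emph{character} of $Y$ is a
continuous homomorphism $\chi:G\to\R$ with $\chi(\Gamma)\subseteq\Z$. The
induced map $Y\to\TT$ is also denoted by $\chi$.

\begin{thm}[Green--Tao--Ziegler {\cite[Theorem 1.3]{GTZ}}]\label{thm:GTZ}
For $s\ge2$ and $\delta>0$ there are a nilmanifold $Y=G/\Gamma$, a continuous
$\Theta:Y\to[-1,1]$ which vanishes somewhere, and $c>0$, with the following
property. Let $f:\{0,\dots,N-1\}\to[-1,1]$, and suppose its extension by zero
to $\Z/2^sN\Z$ has $\|f\|_{U^s}\ge\delta$. Then
$\E_{0\le n<N}f(n)\Theta(g^ny)>c$ for some $g\in G$ and $y\in Y$.
\end{thm}

The statement in \cite{GTZ} allows finitely many nilmanifolds, and complex
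functions of bounded Lipschitz norm. Taking real and imaginary parts and
using the Arzel\`a--Ascoli theorem, one reduces to finitely many real pairs
$(Y_j,\Theta_j)$. The form above follows with $Y=\TT\times\prod Y_j$ and
$\Theta=\sum\rho_j(y_0)\Theta_j(y_j)$, where the $\rho_j:\TT\to[0,1]$ are
continuous, have disjoint supports, and attain the value $1$.

\subsection{Polynomial orbits}
Let $\fg=\fg_1\supseteq\fg_2\supseteq\dots\supseteq\fg_{\varkappa+1}=0$ be
the lower central series of the Lie algebra of $G$, with $\varkappa\ge1$. For
$D\ge1$ let $\widehat\fg$ be the sum over $j$ of the spaces of polynomial
maps $U\to\fg_j$ of degree at most $jD$. This is a nilpotent Lie algebra under
the pointwise bracket. Hence
\[
\Poly_D(U,G)=\exp\widehat\fg
\]
is a simply connected nilpotent Lie group under pointwise multiplication. It
contains every map whose logarithm is a polynomial of degree at most $D$, and
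the logarithms of its elements have degree at most $\varkappa D$.

\begin{thm}[Green--Tao {\cite[Theorem 8.6]{GT}}]\label{thm:GT}
Given $Y=G/\Gamma$, $D,m\ge1$, $\Theta\in C(Y)$ and $\vre>0$, there are a
finite set $\Xi$ of nonzero characters of $Y$ and $C>0$ with the following
property. For all $g\in\Poly_D(\Q^m,G)$ and $N\ge1$, either
\[
\Big|\E_{z\in[N]^m}\Theta(g(z)\Gamma)-\int_Y\Theta\Big|\le\vre,
\]
or there is $\chi\in\Xi$ such that, for every multi-index $\alpha\neq0$, the
distance from $\Delta^\alpha(\chi\circ g)(0)$ to $\Z$ is at most
$CN^{-|\alpha|}$. Here $\Delta^\alpha$ takes $\alpha_i$ unit differences in
the $i$th variable.
\end{thm}

This is the case of equal side lengths, which is not affected by the erratum
to \cite{GT}, for the filtration $G_0=G$, $G_i=\exp\fg_{\lceil i/D\rceil}$.

A map $\phi:U\to Y$ is a \emph{polynomial orbit} if there is $D$ such that,
for every lattice $\Lambda\subset U$, some $g\in\Poly_D(U,G)$ satisfies
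$\phi(v)=g(v)\Gamma$ for all $v\in\Lambda$. Let $\OO_D(U,Y)$ be the set of
such maps for a given $D$. It is invariant under $T_v\phi=\phi(\cdot+v)$ and
under left multiplication by $G$. A finite tuple of polynomial orbits is a
polynomial orbit in the product nilmanifold. A polynomial map $U'\to U$ sends
each lattice into a lattice, so its composition with a polynomial orbit is
again one.

\begin{lem}\label{lem:compact}
Let $\widehat G=\Poly_D(U,G)$, let $\Lambda\subset U$ be a lattice, and let
$\widehat\Gamma=\{g\in\widehat G:g(\Lambda)\subseteq\Gamma\}$. Then
$\widehat G/\widehat\Gamma$ is a nilmanifold, and it embeds in $Y^\Lambda$ by
evaluation. Consequently $\OO_D(U,Y)$ is a compact subset of $Y^U$.
\end{lem}

\begin{proof}
An element of $\widehat G$ is determined by its values on a fixed finite
subset of $\Lambda$, so $\widehat\Gamma$ is discrete. The set $\log\Gamma$
contains an additive subgroup $\mathfrak l$ such that $\mathfrak l\cap\fg_j$
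spans $\fg_j$ for each $j$ \cite[Chapter 5]{CG}. In coordinates given by a
basis of $\Lambda$, the monomials $z^\alpha X$ with
$X\in\mathfrak l\cap\fg_j$ and $|\alpha|\le jD$ lie in $\log\widehat\Gamma$
and span $\widehat\fg$. So $\widehat\Gamma$ lies in no proper connected
subgroup, and is therefore cocompact \cite[Theorem 2.1]{Ra}. Evaluation is a
continuous injection of the compact space $\widehat G/\widehat\Gamma$. Finally
$\OO_D(U,Y)$ is defined by one closed condition for each $\Lambda$.
\end{proof}

A map $P:U\to\TT$ is a \emph{polynomial} if for some $e$ all its differences
of order $e+1$ vanish. The least such $e$ is its degree. If $P$ is not
constant, its \emph{leading form}
\[
\beta(h_1,\dots,h_e)=\Delta_{h_1}\cdots\Delta_{h_e}P
\]
is independent of the base point, symmetric, additive in each variable, and
not identically zero. Since
$\beta(h_1,h_2,\dots)=n\beta(h_1/n,h_2,\dots)$, we see that
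\begin{equation}\label{eq:divisible}
\text{if $nP$ is constant for some integer $n\ge1$, then $P$ is constant.}
\end{equation}
If $\phi$ is a polynomial orbit and $\chi$ is a character, then
$\chi\circ\phi$ is a polynomial. Conversely, by Newton's interpolation
formula, a polynomial $U\to\TT$ is a polynomial orbit in $\TT$. We say that
$\phi$ is \emph{equidistributed} in $Y$ if $\Theta\circ\phi$ has average
$\int_Y\Theta$ for every $\Theta\in C(Y)$.

\begin{lem}\label{lem:equi}
Let $\phi:U\to Y=G/\Gamma$ be a polynomial orbit.
\begin{itemize}
\item[(a)] If no nonzero character of $Y$ is constant along $\phi$, then
$\phi$ is equidistributed in $Y$.
\item[(b)] If $\phi(0)=\Gamma$, there is a connected closed subgroup $G'$,
with $G'\cap\Gamma$ cocompact in $G'$, such that $\phi$ is a polynomial orbit
in $Y'=G'/(G'\cap\Gamma)\subseteq Y$ along which no nonzero character of $Y'$
is constant. In particular, $\phi$ visits each neighborhood of $\phi(0)$ on a
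set of positive lower density along every F{\o}lner sequence.
\item[(c)] A polynomial $U\to\TT$ which vanishes on a set of positive lower
density along a F{\o}lner sequence vanishes identically.
\end{itemize}
\end{lem}

\begin{proof}
(a) Fix $\Theta$ and $\vre$, and take $\Xi$ from Theorem \ref{thm:GT} with
$m=\dim U$. Choose a lattice on which none of the leading forms of the
polynomials $\chi\circ\phi$, $\chi\in\Xi$, vanishes identically, and use a
basis of it to identify $U$ with $\Q^m$. By additivity, for each $\chi\in\Xi$
there is $\alpha\ne0$ such that $\Delta^\alpha(\chi\circ\phi)$ is a nonzero
constant. Apply Theorem \ref{thm:GT} to $\phi(v+\cdot)$ on $\Z^m$. For $N$
large, independently of $v\in U$, the second alternative is impossible. So
the average of $\Theta\circ\phi$ on every translate of $[N]^m$ is within
$\vre$ of $\int\Theta$.

(b) We use induction on $\dim G$. Suppose a nonzero character is constant
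along $\phi$. It is an integer multiple of a character $\chi$ with
$\chi(\Gamma)=\Z$, and $\chi\circ\phi=0$ by \eqref{eq:divisible}. The group
$G'=\ker\chi$ is connected, has smaller dimension, and meets $\Gamma$ in a
cocompact subgroup. Fix $\gamma\in\Gamma$ with $\chi(\gamma)=1$. If
$\phi=g\Gamma$ on a lattice $\Lambda$, with $g\in\Poly_D(U,G)$, then
$\chi\circ g$ is a real polynomial of degree at most $D$ with integer values
on $\Lambda$. The map $g'=g\gamma^{-\chi\circ g}$ lies in $\Poly_D(U,G)$ and
takes values in $G'$, so it lies in $\Poly_{\varkappa D}(U,G')$. Also
$\phi=g'\Gamma$ on $\Lambda$. Thus $\phi$ is a polynomial orbit in
$G'/(G'\cap\Gamma)$, and the induction hypothesis applies. The last assertion
follows from (a), since Haar measure on $Y'$ has full support.

(c) By \eqref{eq:divisible} and (a), a nonconstant polynomial is
equidistributed in $\TT$, so its zero set has density zero.
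\end{proof}

\section{Proofs of the main theorems}\label{sec:main}

Fix a number field $K$ and $d\ge2$. Let $V=K^d$, let $W$ be the space of row
vectors of length $d$ over $K$, and let $\MM$ be the space of $d\times d$
matrices over $K$. All three are finite dimensional over $\Q$. For $u\in V$
and $\xi\in W$, the product $u\xi\in\MM$ has rank at most one.

Write $F=\{p_1,\dots,p_k\}$. In proving Theorem \ref{thm:recurrence} we may
enlarge $F$, and replace it by its image under an element of $\SL_d(K)$. So
we assume that $k\ge3$ and that the second coordinates $y_1,\dots,y_k$ of the
points are distinct. Put $s=2^{k-1}-1$.

We will compare an average over $\SL_d(K)$ with the average over all of
$\MM$, which is positive by Theorem \ref{thm:FK}.

\subsection{Averaging along shears}\label{sec:shears}
Let $E_{ij}$ be the matrix units. By Gaussian elimination, every element of
$\SL_d(K)$ is a product of a bounded number of matrices $I+zE_{ij}$, $i\ne j$.
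Hence there is a surjective polynomial map $L_0:K^J\to\SL_d(K)$ for some $J$.
For $(z,n,b,a)\in\ZZ=K^J\times K^{d-1}\times K\times K$, with
$n=(n_2,\dots,n_d)$, define
\begin{equation}\label{eq:param}
\LL(z,n,b,a)=L_0(z)\,(I+bE_{12})\Big(I+\sum_{j=2}^dn_jE_{j1}\Big)(I+aE_{12}).
\end{equation}
This is a polynomial map from $\ZZ$ onto $\SL_d(K)$.

The group of maps $x\mapsto\alpha x+\alpha'$ of $K$, $\alpha\ne0$, is
solvable, so there is a mean $\Mean$ on $K$ invariant under all of them. It
gives finite sets measure zero. Applying it to one coordinate after another
gives a translation invariant mean $\Mean_z\Mean_n\Mean_b\Mean_a$ on $\ZZ$.
For bounded Borel functions on a $V$-system, put
\[
\cA(f_1,\dots,f_k)=\Mean_z\Mean_n\Mean_b\Mean_a
\int\prod_{i=1}^kT_{\LL(z,n,b,a)p_i}f_i\,d\mu .
\]
For a $U$-system, $\ell\ge1$ and a nonempty finite $\Phi\subset U$, put
\[
N_{\ell,\Phi}(f)=\E_{t^0,t^1\in\Phi^\ell}\int\prod_{\omega\in\{0,1\}^\ell}
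T_{t^\omega}f\,d\mu\ \ge0,\qquad N_\ell(f)=\inf_\Phi N_{\ell,\Phi}(f).
\]

\begin{lem}\label{lem:vN}
Let $U$ be a finite dimensional $K$-vector space with a translation invariant
mean $\Mean'$. Let $c_0,\dots,c_\ell\in K$ be distinct, and let
$f_0,\dots,f_\ell$ be functions on a $U$-system, bounded by $1$. Then for
every nonempty finite $\Phi\subset U$,
\[
\Big|\Mean'_w\int\prod_{i=0}^\ell T_{c_iw}f_i\,d\mu\Big|^{2^\ell}
\le N_{\ell,\Phi}(f_0).
\]
\end{lem}

\begin{proof}
For $t\in\Phi^\ell$, replace $w$ by $w+\sum_{j\ge1}t_j/(c_0-c_j)$, and
compose the integrand with the translation by
$-\sum_{j\ge1}c_jt_j/(c_0-c_j)$. This does not change the expression. The
function $f_i$ is now translated by
\[
c_iw+\sum_{j=1}^\ell\frac{c_i-c_j}{c_0-c_j}\,t_j .
\]
For $i\ge1$ this does not depend on $t_i$, and for $i=0$ it equals
$c_0w+t_1+\dots+t_\ell$. Average over $t$, apply \eqref{eq:box} for each $w$
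and each point of the system, and use Jensen's inequality and the invariance
of $\mu$.
\end{proof}

\begin{prop}\label{prop:control}
If $|f_i|\le1$ for all $i$, then for each $j$,
\[
|\cA(f_1,\dots,f_k)|^{2^{k-1}}\le N_s(f_j)^{2^{-s}}.
\]
\end{prop}

\begin{proof}
Let $L'=\LL(z,n,b,0)$ and let $w$ be its first column, so that
\[
w=L_0(z)(1+bn_2,n_2,\dots,n_d)^{\mathsf T},\qquad
\LL(z,n,b,a)p_i=L'p_i+ay_iw .
\]
Thus the last shear moves the points in the direction $w$, with distinct
speeds $y_i$. Apply Lemma \ref{lem:vN} to the action $a\mapsto T_{aw}$ of $K$
and the functions $T_{L'p_i}f_i$. For every nonempty finite $\Phi\subset K$
we get
\[
\Big|\Mean_a\int\prod_iT_{\LL p_i}f_i\,d\mu\Big|^{2^{k-1}}
\le\E_{t^0,t^1\in\Phi^{k-1}}I_t(w),\qquad
I_t(w)=\int\prod_{\omega\in\{0,1\}^{k-1}}T_{t^\omega w}f_j\,d\mu .
\]
By Jensen's inequality, and since the average over $t$ is finite,
\[
|\cA(f_1,\dots,f_k)|^{2^{k-1}}\le
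\Mean_z\,\E_{t^0,t^1}\,\Mean_n\Mean_b\,I_t(w).
\]

Fix $z$. When $n_2\ne0$, the affine invariance of $\Mean_b$ lets us replace
$1+bn_2$ by $b$ in the formula for $w$. The set $\{n_2=0\}$ has mean zero.
Hence $w$ is distributed according to a translation invariant mean on $V$.
If the $s+1$ numbers $t^\omega$ are distinct, Lemma \ref{lem:vN} for the
action of $V$ gives $|\Mean_n\Mean_bI_t(w)|\le N_s(f_j)^{2^{-s}}$. The
proportion of $(t^0,t^1)$ for which they are not distinct is at most
$4^k/\#\Phi$. Letting $\#\Phi\to\infty$ proves the claim.
\end{proof}

\subsection{Passing to polynomial orbits}
A \emph{nil-extension} of a $V$-system $(X,\mu)$ is an invariant probability
measure $\lambda$ on $X\times\OO_D(V,Y)$, for some $D$ and some nilmanifold
$Y$, whose first marginal is $\mu$. By Lemma \ref{lem:compact} it is again a
$V$-system. We denote its points by $(x,\psi)$.

\begin{lem}\label{lem:inverse}
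For every $\vre>0$ there is $\eta>0$ with the following property. If $h$ is a
Borel function on a $V$-system, $|h|\le1$ and $N_s(h)\ge\vre$, then there are
a nil-extension $\lambda$ and a continuous $\Theta:Y\to[-1,1]$ with
$\int h(x)\Theta(\psi(0))\,d\lambda\ge\eta$.
\end{lem}

\begin{proof}
Identify $V$ with $\Q^m$. Take $Y,\Theta,c$ from Theorem \ref{thm:GTZ} for
$\delta=\frac\vre2(2^{s}s^{m})^{-s}$. For $j\ge1$ let $N=j\cdot j!$, and
\[
\Phi_j=\tfrac1{j!}\{0,\dots,N-1\}^m,\qquad
\Psi_j=\tfrac1{j!}\{0,\dots,sN-1\}^m .
\]
Then $(\Psi_j)$ is a F{\o}lner sequence, and a sum of $s$ elements of
$\Phi_j$ lies in $\Psi_j$. The linear form
$\iota(v)=j!\sum_iv_i(sN)^{i-1}$ maps $\Psi_j$ bijectively onto
$\{0,\dots,N'-1\}$, where $N'=(sN)^m$.

Since $N_{s,\Phi_j}(h)\ge\vre$, the set $X_j$ of those $x$ for which
\[
\E_{t^0,t^1\in\Phi_j^s}\prod_\omega h(T_{t^\omega}x)\ge\vre/2
\]
has measure at least $\vre/2$. Let $x\in X_j$. Fixing a suitable $t^1$, we
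find functions $b_i$, bounded by $1$ and independent of $t_i$, such that
\[
\E_{t\in\Phi_j^s}\,h(T_{t_1+\dots+t_s}x)\prod_ib_i(t)\ge\vre/2 .
\]
Define $f$ on $\Z/2^sN'\Z$ by $f(\iota(v))=h(T_vx)$ for $v\in\Psi_j$, and by
zero elsewhere. Transport each $b_i$ by $\iota$, setting it to zero unless all
its $s-1$ variables lie in $\iota(\Phi_j)$. The set $\iota(\Phi_j)$ has
density $(2^ss^m)^{-1}$ in this cyclic group, so \eqref{eq:box} gives
$\|f\|_{U^s}\ge\delta$. By Theorem \ref{thm:GTZ} there are $g,y$ such that
$\psi_x(v)=\exp(\iota(v)\log g)\,y$, which belongs to $\OO_1(V,Y)$, satisfies
\[
\E_{v\in\Psi_j}h(T_vx)\Theta(\psi_x(v))>c .
\]
This is an open condition on $\psi_x$. We may therefore choose $\psi_x$
measurably, as the first suitable element of a countable dense subset of
$\OO_1(V,Y)$. For $x\notin X_j$, let $\psi_x$ be constant and equal to a zero
of $\Theta$.

Let $\lambda_j$ be the distribution of $(T_vx,T_v\psi_x)$, where $x$ has law
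$\mu$ and $v$ is uniform in $\Psi_j$. Its first marginal is $\mu$, and
$\int h(x)\Theta(\psi(0))\,d\lambda_j\ge c\vre/2$. Any weak limit point
$\lambda$ is invariant, by the F{\o}lner property. The inequality passes to
$\lambda$, because the first marginal is fixed and $h$ can be approximated in
$L^1(\mu)$ by continuous functions. Take $\eta=c\vre/2$.
\end{proof}

\begin{prop}\label{prop:decomposition}
Let $f:X\to[0,1]$ be a Borel function on a $V$-system, and let $\vre>0$.
There is a nil-extension in which the conditional expectation $\bar f$ of
$f$ given $\psi$ satisfies $N_s(f-\bar f)<\vre$.
\end{prop}

\begin{proof}
Take $\eta$ from Lemma \ref{lem:inverse}. Choose a nil-extension for which
$\|\bar f\|_2^2$ is within $\eta^2/2$ of its supremum over all
nil-extensions. Suppose that $N_s(f-\bar f)\ge\vre$. Apply Lemma
\ref{lem:inverse} to this extension and to $h=f-\bar f$. We get an invariant
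measure on triples $(x,\psi,\psi')$ with
$\int(f-\bar f)\Theta(\psi'(0))\ge\eta$. The pair $(\psi,\psi')$ is a
polynomial orbit in a product nilmanifold, so this is a nil-extension of $X$.
The conditional expectation $\bar f'$ of $f$ given $(\psi,\psi')$ satisfies
$\int(\bar f'-\bar f)\Theta(\psi'(0))\ge\eta$. Hence
$\|\bar f'\|_2^2-\|\bar f\|_2^2=\|\bar f'-\bar f\|_2^2\ge\eta^2$, contrary to
our choice.
\end{proof}

\subsection{Polynomial orbits do not detect the determinant}
The next lemma is the only place where it is essential that $K$ is
algebraic. For $K=\Q$ and $d=2$, the idea is that $\det L$ changes sign when
the columns of $L$ are exchanged, whereas the quadratic part of a function of
$Lp$ pairs these columns symmetrically.

\begin{lem}\label{lem:algebra}
Let $e\ge1$, and let $b:\MM^e\to\Q$ be symmetric and $\Q$-multilinear.
Suppose that
\begin{itemize}
\item[(i)] $b(u\xi,\dots,u\xi)=0$ for all $u\in V$ and $\xi\in W$;
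\item[(ii)] for each $(u_1,\dots,u_e)\in V^e$ there are $\Q$-multilinear
forms $q_i:K^e\to\Q$ such that for all $\xi_1,\dots,\xi_e\in W$,
\[
b(u_1\xi_1,\dots,u_e\xi_e)=\sum_{i=1}^kq_i(\xi_1p_i,\dots,\xi_ep_i).
\]
\end{itemize}
Then $b=0$.
\end{lem}

\begin{proof}
Let $\sigma$ range over the embeddings $K\to\C$. The map
$x\mapsto(\sigma x)_\sigma$ identifies $K\otimes_\Q\C$ with
$\bigoplus_\sigma\C$, and likewise for $V$, $W$ and $\MM$. So there are unique
$\C$-multilinear forms $b_\bs$ on complex matrices, indexed by
$\bs=(\sigma_1,\dots,\sigma_e)$, with
\[
b(L_1,\dots,L_e)=\sum_\bs b_\bs(\sigma_1L_1,\dots,\sigma_eL_e).
\]
Similarly $q_i(x_1,\dots,x_e)=\sum_\bs c_{i,\bs}\prod_j\sigma_jx_j$. Extend
the identity in (ii) multilinearly from $W$ to $W\otimes_\Q\C$ and compare
components. For all complex row vectors $\zeta_1,\dots,\zeta_e$ we get
\[
b_\bs\big((\sigma_1u_1)\zeta_1,\dots,(\sigma_eu_e)\zeta_e\big)
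=\sum_ic_{i,\bs}\prod_j\zeta_j(\sigma_jp_i).
\]
If $\sigma_j=\sigma_l$, the right side is unchanged when $\zeta_j$ and
$\zeta_l$ are exchanged. Each $\sigma V$ spans $\C^d$, so
$b_\bs(v_1\zeta_1,\dots,v_e\zeta_e)$ has this symmetry for all
$v_1,\dots,v_e\in\C^d$. Since $b$ is symmetric, this expression is also
unchanged when $(v_j,\zeta_j)$ and $(v_l,\zeta_l)$ are exchanged, and hence
when only $v_j$ and $v_l$ are. By polarization, it now suffices to show that
\begin{equation}\label{eq:diagonal}
b_\bs(v_{\sigma_1}\zeta_{\sigma_1},\dots,v_{\sigma_e}\zeta_{\sigma_e})=0
\end{equation}
for all families $(v_\sigma,\zeta_\sigma)_\sigma$ of complex columns and rows.

The sum over $\bs$ of the left side of \eqref{eq:diagonal} is a polynomial on
$(V\times W)\otimes_\Q\C$. By (i) it vanishes on $V\times W$, so it vanishes
identically. Separate it according to its degree in each $v_\sigma$. The
terms with given degrees correspond to the rearrangements of a single $\bs$,
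and they are all equal by the symmetry of $b$. This proves
\eqref{eq:diagonal}.
\end{proof}

\begin{prop}\label{prop:nil}
Let $\psi:V\to Y=G/\Gamma$ be a polynomial orbit, and define
\[
\phi:\MM\to Y^k,\qquad\phi(L)=(\psi(Lp_1),\dots,\psi(Lp_k)).
\]
For every $\Theta\in C(Y^k)$, the functions $\Theta\circ\phi$ on $\MM$ and
$\Theta\circ\phi\circ\LL$ on $\ZZ$ have averages, and these averages are
equal.
\end{prop}

\begin{proof}
Say $\psi\in\OO_D(V,Y)$, and put $D'=\varkappa D$. After a left translation
we may assume that $\psi(0)=\Gamma$. Apply Lemma \ref{lem:equi}(b) to $\phi$,
obtaining $G'\subseteq G^k$ and $Y'\subseteq Y^k$. Then $\phi$ is
equidistributed in $Y'$, and it suffices to show that $\phi\circ\LL$ is too.
Suppose not. By Lemma \ref{lem:equi}(a), there is a nonzero character $\chi$
of $Y'$ such that the polynomial $P=\chi\circ\phi:\MM\to\TT$ is constant on
$\LL(\ZZ)=\SL_d(K)$. By the choice of $Y'$, it is not constant on $\MM$. Let
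$e\ge1$ be its degree and $\beta$ its leading form. We will show that
$\beta=0$, which is a contradiction.

\medskip\noindent\emph{Step 1: shears.} We claim that
\begin{equation}\label{eq:rankone}
\beta(u\xi,\dots,u\xi)=0\qquad(u\in V,\ \xi\in W).
\end{equation}
Since $d\ge2$, there is $L\in\SL_d(K)$ with $\xi L^{-1}u=0$. Then
$\det(L+au\xi)=1$ for all $a\in K$. So $P$ is constant on this line, and
$\Delta_{u\xi}^eP(L)=0$.

\medskip\noindent\emph{Step 2: relations coming from $F$.} Take tensor powers
over $\Q$. Let $\cK\subseteq W^{\otimes e}$ be the common kernel of the $k$
linear maps
\[
W^{\otimes e}\to K^{\otimes e},\qquad
\xi_1\otimes\dots\otimes\xi_e\mapsto\xi_1p_i\otimes\dots\otimes\xi_ep_i .
\]
Let $\tau=\sum_\nu\xi_1^\nu\otimes\dots\otimes\xi_e^\nu\in\cK$, the sum being
finite. We claim that for all $u=(u_1,\dots,u_e)\in V^e$,
\begin{equation}\label{eq:relation}
\beta_\tau(u):=\sum_\nu\beta(u_1\xi_1^\nu,\dots,u_e\xi_e^\nu)=0 .
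\end{equation}
We first prove this for a set of $u$ of positive density.

Choose a lattice $\Lambda\subset K$ containing all the $\xi_j^\nu p_i$. Let
$\widehat G=\Poly_D(K^e,G)$, and let $\widehat G/\widehat\Gamma$ be the
nilmanifold of Lemma \ref{lem:compact} for the lattice $\Lambda^e$. For
$u\in V^e$, the map
\[
\psi_u:\Lambda^e\to Y,\qquad\psi_u(c)=\psi(c_1u_1+\dots+c_eu_e)
\]
is a point of $\widehat G/\widehat\Gamma$, and $\psi_0$ is the identity
coset. Moreover $u\mapsto\psi_u$ is a polynomial orbit. Indeed, if $u$ ranges
over a lattice, all the vectors $\sum c_ju_j$ lie in one lattice of $V$, on
which $\psi=g\Gamma$ for some $g\in\Poly_D(V,G)$. Then $\psi_u$ is represented
by the element $c\mapsto g(\sum c_ju_j)$ of $\widehat G$, whose logarithm is
a polynomial in $u$ of degree at most $D'$. Let $\Omega$ be a neighborhood of
the identity in $\widehat G$, to be chosen below. By Lemma \ref{lem:equi}(b),
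the set
\[
\mathcal R=\{u\in V^e:\psi_u=g_u\widehat\Gamma\text{ for some }g_u\in\Omega\}
\]
has positive lower density.

There is a neighborhood $\mathcal U$ of the identity in $G^k$ such that
$x\in\mathcal U$ and $x\Gamma^k\in Y'$ imply $x\in G'$. This holds because
$G^k\to Y^k$ is injective near the identity, and $G'\to Y'$ is open. Also
$\chi\circ\exp$ is linear on the Lie algebra of $G'$. Extend it to a linear
functional on $\fg^k$, written as $(X_i)\mapsto\sum_i\chi_i(X_i)$. For
$u\in\mathcal R$ and $n\in\Z^e$ put
\[
x^\nu_i(n)=g_u(n_1\xi_1^\nu p_i,\dots,n_e\xi_e^\nu p_i),\qquad
\rho_\nu(n)=\sum_{i=1}^k\chi_i(\log x^\nu_i(n)).
\]
Then $\rho_\nu$ is a real polynomial of degree at most $D'$, and
\[
\phi\Big(\sum_jn_ju_j\xi_j^\nu\Big)=(x_1^\nu(n),\dots,x_k^\nu(n))\,\Gamma^k .
\]
Choose $\Omega$ so small that, whenever $g_u\in\Omega$, for all $\nu$ and all
$n\in\{0,\dots,D'\}^e$ we have $(x_i^\nu(n))_i\in\mathcal U$ and
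$|\rho_\nu(n)|<2^{-D'}$. For these $n$ the tuple $(x_i^\nu(n))_i$ lies in
$G'$, and therefore
\begin{equation}\label{eq:local}
\rho_\nu(n)\equiv P\Big(\sum_jn_ju_j\xi_j^\nu\Big)\pmod1 .
\end{equation}

If $e<|\alpha|\le D'$, then $\Delta^\alpha\rho_\nu(0)$ is an integer by
\eqref{eq:local}, and it has absolute value less than $1$. So it is zero, and
Newton's formula shows that $\deg\rho_\nu\le e$. Hence the mixed difference
$\Delta^{(1,\dots,1)}\rho_\nu(0)$ is the coefficient of $n_1\cdots n_e$ in
$\rho_\nu$. By \eqref{eq:local}, this difference is congruent to
$\beta(u_1\xi_1^\nu,\dots,u_e\xi_e^\nu)$.

Let $q_i(c_1,\dots,c_e)$ be the coefficient of $n_1\cdots n_e$ in
$\chi_i(\log g_u(n_1c_1,\dots,n_ec_e))$. This is a $\Q$-multilinear map
$K^e\to\R$ which does not depend on $\nu$. We have shown that
\[
\beta_\tau(u)\equiv\sum_{i=1}^k\sum_\nu
q_i(\xi_1^\nu p_i,\dots,\xi_e^\nu p_i)\pmod 1 .
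\]
Each inner sum is zero because $\tau\in\cK$. Thus the polynomial
$\beta_\tau:V^e\to\TT$ vanishes on $\mathcal R$, and Lemma \ref{lem:equi}(c)
gives \eqref{eq:relation}.

\medskip\noindent\emph{Step 3: conclusion.} Tensor products of $\Q$-vector
spaces over $\Z$ and over $\Q$ agree, so $\beta$ defines a homomorphism
$\MM^{\otimes e}\to\TT$. Let $\mathcal N\subseteq\MM^{\otimes e}$ be the
subgroup generated by
\begin{itemize}
\item the differences between a tensor and its permutations;
\item the tensors $(u\xi)^{\otimes e}$, for $u\in V$ and $\xi\in W$;
\item the tensors $\sum_\nu u_1\xi_1^\nu\otimes\dots\otimes u_e\xi_e^\nu$,
for $u\in V^e$ and $\tau\in\cK$ as in Step 2.
\end{itemize}
By symmetry, \eqref{eq:rankone} and \eqref{eq:relation}, $\beta$ vanishes on
$\mathcal N$. The first and third families are closed under rational scalars,
and $\frac1n(u\xi)^{\otimes e}=n^{e-1}(\frac un\xi)^{\otimes e}$. So
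$\mathcal N$ is a $\Q$-subspace.

A linear functional $b:\MM^{\otimes e}\to\Q$ which vanishes on $\mathcal N$ is
symmetric and satisfies (i) of Lemma \ref{lem:algebra}. It also satisfies
(ii), since a functional on $W^{\otimes e}$ which vanishes on $\cK$ is a sum
of functionals factoring through the $k$ maps that define $\cK$. Hence $b=0$.
It follows that $\mathcal N=\MM^{\otimes e}$, and $\beta=0$.
\end{proof}

\subsection{Completing the proofs}

\begin{proof}[Proof of Theorem \ref{thm:recurrence}]
Take $S,R$ from Theorem \ref{thm:FK} for $F$ and $\delta/4$. Put
\[
c_0=\frac{(\delta/4)(\delta/2)^k}{R\,\#S},
\]
and choose $\vre>0$ with $k\,\vre^{2^{-s-k+1}}\le c_0/2$. Apply Proposition
\ref{prop:decomposition} to $f=1_A$ and this $\vre$. We obtain a
nil-extension $\lambda$ and a function $\bar f$ of $\psi$ alone, with
$0\le\bar f\le1$, $\int\bar f\ge\delta$ and $N_s(f-\bar f)<\vre$. For
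$L\in\MM$ let
\[
H(L)=\int\prod_{i=1}^kT_{Lp_i}\bar f\,d\lambda .
\]

We claim that $H$ on $\MM$ and $H\circ\LL$ on $\ZZ$ have a common average
$\bar H$. Suppose first that $\bar f(\psi)$ is a continuous function of
finitely many values $\psi(v_1),\dots,\psi(v_l)$. For each $\psi$, apply
Proposition \ref{prop:nil} to the polynomial orbit
$v\mapsto(\psi(v+v_j))_{j\le l}$ in $Y^l$. The claim then follows by dominated
convergence along each F{\o}lner sequence. A general $\bar f$ is an $L^1$
limit of such functions with values in $[0,1]$, and the corresponding
functions $H$ converge uniformly. This proves the claim. In particular
$\cA(\bar f,\dots,\bar f)=\bar H$.

Next we show that $\bar H\ge c_0$. Fix $L\in\MM$. Since
$\lambda\{\bar f\ge\delta/2\}\ge\delta/2$, with probability at least
$\delta/4$ the set $\{v\in S:T_{Lv}\bar f\ge\delta/2\}$ has at least
$(\delta/4)\#S$ elements. It then contains some $v+\ell F$ with $\ell\in[R]$.
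For each $\ell$ there are at most $\#S$ possible $v$. By the invariance of
$\lambda$,
\[
\#S\sum_{\ell=1}^RH(\ell L)\ge(\delta/4)(\delta/2)^k .
\]
Multiplication by $\ell$ is an automorphism of $\MM$, so $L\mapsto H(\ell L)$
also has average $\bar H$. Averaging over $L$ gives $\bar H\ge c_0$.

Finally, replace $f$ by $\bar f$ in one argument of $\cA$ at a time. By
Proposition \ref{prop:control},
\[
\cA(f,\dots,f)\ge\bar H-k\,\vre^{2^{-s-k+1}}\ge c_0/2 .
\]
The left side is a mean of the numbers $\mu(\bigcap_iT_{Lp_i}^{-1}A)$ with
$L\in\SL_d(K)$. So one of them is at least $c=c_0/3$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:large} and \ref{thm:parallelogram}]
Let $K\subset\R$ be the number field generated by the coordinates of $F$, and
let $Q=\diag(t,1,\dots,1)$. Let $\mathfrak m$ be a translation invariant mean
on $\R^d$ with $\mathfrak m(E)>0$. Push $\mathfrak m$ forward by the map
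\[
\R^d\to X=\{0,1\}^{K^d},\qquad v\mapsto\big(1_E(v+Qw)\big)_{w\in K^d}.
\]
This gives a positive functional on $C(X)$, hence a shift invariant
probability measure $\mu$. The clopen set $A=\{x:x(0)=1\}$ has
$\mu(A)=\mathfrak m(E)$. By Theorem \ref{thm:recurrence}, for some
$L\in\SL_d(K)$,
\[
\mathfrak m\{v:v+QLF\subseteq E\}=\mu\Big(\bigcap_{p\in F}T_{Lp}^{-1}A\Big)>0 .
\]
As $\det(QL)=t$, this proves Theorem \ref{thm:large}. For Theorem
\ref{thm:parallelogram}, take $F=\{0,1\}^2$ and let $E$ be a large color
class.
\end{proof}

\section{A finitary version and a transcendental obstruction}
\label{sec:finitary}

\begin{proof}[Proof of Theorem \ref{thm:finitary}]
Suppose the theorem fails. For each $j$ put $q_j=j!$, and choose
$N_j\ge jq_j$ and a set $S_j\subseteq[N_j]^d$ of density at least $\delta$
which contains no $v+LF$ with $v,L$ integral and $\det L=q_j^d$. The sets
$\Psi_j=q_j^{-1}[N_j]^d$ form a F{\o}lner sequence in $\Q^d$. Let
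$x_j\in\{0,1\}^{\Q^d}$ be the indicator function of $q_j^{-1}S_j$. Let $\mu$
be a weak limit point of the distributions of $T_vx_j$, with $v$ uniform in
$\Psi_j$. Then $\mu$ is invariant, and $A=\{x:x(0)=1\}$ has $\mu(A)\ge\delta$.

Theorem \ref{thm:recurrence} gives $L\in\SL_d(\Q)$ for which the clopen set
$\bigcap_pT_{Lp}^{-1}A$ has positive measure. So for infinitely many $j$ there
is $v\in\Psi_j$ with $q_jv+q_jLF\subseteq S_j$. For large $j$ the matrix
$q_jL$ is integral and has determinant $q_j^d$, a contradiction.
\end{proof}

We now turn to sets with transcendental coordinates. The last step of the
next proof, which turns an inhomogeneous linear identity into a coloring, is
the classical argument of \cite{EGMRSS}. Let $\mathbf e_1,\dots,\mathbf e_d$
be the standard basis, and let $\Pi$ be the set of bijections
$\pi:[d]\to\{0,\dots,d-1\}$, with their usual signs.

\begin{prop}\label{prop:transcendental}
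Let $\theta\in\R$ be transcendental, and let
\[
F_\theta=\Big\{\sum_{j\in S}\theta^{\pi(j)}\mathbf e_j:
\pi\in\Pi,\ S\subseteq[d]\Big\}.
\]
There is a coloring of $\R^d$ with $2^dd!$ colors in which no set
$v+LF_\theta$, with $v\in\R^d$ and $L\in\SL_d(\R)$, is monochromatic.
\end{prop}

\begin{proof}
Extend $\{\theta\}$ to a transcendence basis of $\R$ over $\Q$. This yields a
derivation $\partial:\R\to\R$ with $\partial\theta=1$, which we apply to
vectors coordinatewise. Put
\[
q(x)=\det(x,\partial x,\dots,\partial^{d-1}x)\qquad(x\in\R^d).
\]
This is the diagonal of a $\Q$-multilinear form of degree $d$. Hence for all
$v,u_1,\dots,u_d\in\R^d$,
\begin{equation}\label{eq:polarize}
\sum_{S\subseteq[d]}(-1)^{d-\#S}q\Big(v+\sum_{j\in S}u_j\Big)
=\sum_{\rho\in\mathrm{Sym}(d)}
\det(u_{\rho(1)},\partial u_{\rho(2)},\dots,\partial^{d-1}u_{\rho(d)}).
\end{equation}
Take $u_j=a_jL\mathbf e_j$ with $a_j\in\R$. By the Leibniz rule, the right
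side has the form
\[
\sum_{|\alpha|\le d(d-1)/2}c_\alpha(L)\prod_j\partial^{\alpha_j}a_j .
\]
If $\alpha\in\Pi$, then no derivative falls on $L$, and
$c_\alpha(L)=\sgn(\alpha)\det L$.

Now set $a_j=\theta^{\pi(j)}$, multiply by $\sgn(\pi)$, and sum over
$\pi\in\Pi$. The product $\prod_j\partial^{\alpha_j}a_j$ becomes the
determinant of the matrix $(\partial^{\alpha_j}\theta^i)$, where $j\in[d]$ and
$0\le i<d$. It vanishes unless the $\alpha_j$ are distinct. As
$|\alpha|\le d(d-1)/2$, this forces $\alpha\in\Pi$, and then the determinant
is $\sgn(\alpha)\prod_{i<d}i!$. With $\kappa=\prod_{i\le d}i!$ we obtain
\begin{equation}\label{eq:identity}
\sum_{\pi\in\Pi}\sum_{S\subseteq[d]}\sgn(\pi)(-1)^{d-\#S}\,
q\Big(v+L\sum_{j\in S}\theta^{\pi(j)}\mathbf e_j\Big)=\kappa\det L .
\end{equation}

The left side has $r=2^dd!$ terms, half with each sign. Divide $\TT$ into $r$
half-open arcs of length $1/r$, and color $x$ by the arc containing
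$q(x)/2\kappa$. If $v+LF_\theta$ is monochromatic, pair off terms of opposite
signs. The left side of \eqref{eq:identity}, divided by $2\kappa$, is then at
distance less than $1/2$ from an integer. If $\det L=1$, it equals $1/2$.
\end{proof}

For $d=2$ the two terms with $S=\varnothing$ cancel. So the conclusion already
holds for the six points
\[
(1,0),\quad(\theta,0),\quad(0,1),\quad(0,\theta),\quad(1,\theta),\quad(\theta,1).
\]

\begin{proof}[Proof of Corollary \ref{cor:minimal}]
Suppose $K$ is algebraic, and take a coloring of $K^d$. Some color class $E$
has positive measure for an invariant mean on $K^d$. A finite set
$F\subset K^d$ has its coordinates in a number field contained in $K$. The
proof of Theorem \ref{thm:large}, with $K^d$ in place of $\R^d$ and $Q=I$,
gives $g\in\ASL_d(K)$ with $gF\subseteq E$. Since $F$ is arbitrary, the orbit
closure of the coloring contains a constant coloring. This proves (i).

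Suppose $K$ contains a transcendental number $\theta$. Restrict the coloring
of Proposition \ref{prop:transcendental} to $K^d$. No element of its orbit
closure is constant on $F_\theta$. So this orbit closure contains a minimal
subsystem, but no fixed point.
\end{proof}

\section{Questions and concluding remarks}\label{sec:questions}

\subsection{Shears in a single direction}\label{sec:subgroups}
The theorem of \cite{SSW} holds for the solvable group generated by
translations, one diagonal flow, and the shears in one direction. The
following example, which is of the kind used in \cite{Ko}, shows that Theorem
\ref{thm:parallelogram} does not. Color $(x,y)$ by the quarter of $\R/2\Z$
which contains $xy$. The alternating sum of $xy$ over the vertices of a
parallelogram of area one with a horizontal side is $\pm1$, so these vertices
cannot all have the same color. This is why \eqref{eq:param} involves both
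upper and lower triangular matrices.

\begin{question}
Which subgroups of $\SL_d(\Q)$ can replace $\SL_d(\Q)$ in Theorem
\ref{thm:recurrence}?
\end{question}

\subsection{Other configurations}
Theorem \ref{thm:large} and Proposition \ref{prop:transcendental} leave open
the classification of individual sets with transcendental coordinates.

\begin{question}
For which finite $F\subset\R^2$ does every coloring of the plane contain a
monochromatic image of $F$ under $\ASL_2(\R)$? Does every set of four points
have this property?
\end{question}

\subsection{Bounds}
Our proof uses compactness and gives no explicit bound in Theorem
\ref{thm:finitary}.

\begin{question}
Let $F=\{0,1\}^2$. Is there a set $\mathcal D(\delta)$ of positive integers,
of cardinality bounded independently of $\delta$ and with elements at most
$\exp(\delta^{-O(1)})$, such that for large $N$ every subset of $[N]^2$ of
density $\delta$ contains a parallelogram with area in $\mathcal D(\delta)$?
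\end{question}

\end{document}
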